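\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\def\la{\lambda}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\ka{\kappa}
\def\ve{\varepsilon}
\def\cc{\mathbb C}
\def\EE{\mathbb E}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cO{\mathcal O}
\def\fX{\mathfrak X}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}

\title[On the shapes with universal tensor squares]
{On the shapes with universal tensor squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the partitions $\la\vdash n$ for which $\chi^\la\cdot\chi^\la$
contains every irreducible character of~$S_n$, when $n$ is large and
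$\la_1\le n^{3/4-\ve}$. They are exactly the self-conjugate partitions other
than the squares. The exponent $3/4$ is optimal. In particular, the property in
the Saxl conjecture holds for almost all self-conjugate partitions, and for all
large self-conjugate Plancherel shapes. For a large square shape, exactly twelve
characters are missing. For balanced shapes, we also find every multiplicity
up to a factor~$e^{O(n)}$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Which irreducible characters of $S_n$ have a square that contains all
irreducible characters? Are such characters rare, or are they the rule?
Recall that the \emph{Kronecker coefficients} are defined by
$$\chi^\la\cdot\chi^\mu\,=\,\sum_{\nu\vdash n}\, g(\la,\mu,\nu)\,\chi^\nu .$$
We call $\la\vdash n$ \emph{universal} if $g(\la,\la,\nu)>0$ for all
$\nu\vdash n$. The \emph{tensor square conjecture} asserts that universal
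partitions exist for all large~$n$, and the \emph{Saxl conjecture} asserts that
the staircases are universal, see~\cite{HSTZ,PPV}. After many partial results
(see e.g.~\cite{HR,Ike,LS}), proofs of both appeared in 2026.

\begin{thm}[OpenAI \cite{OAI1,OAI2}, see also~\cite{Slo2}]\label{t:saxl}
Every staircase $(k,k-1,\ldots,1)$ is universal. For every $n\ne2,4,9$, there
is a universal partition of~$n$.
\end{thm}

This leaves open the question: {\bf\emph{Which shapes are universal?}}
In their study of the largest Kronecker coefficients, Pak, Panova and
Yeliussizov pointed to the Plancherel shapes as the natural
candidates~\cite[\S3.5]{PPY}. They noted that the sign character forces
$\la=\la'$, and mentioned further small constraints on~$\la$.

We show that for large $n$ and in a very wide range of shapes, there is only one
further constraint: $\la$ cannot be a square. The proof does not use
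Theorem~\ref{t:saxl}.

\subsection{Universal partitions}

\begin{thm}\label{t:main}
Fix $\theta<3/4$. For all $n$ large enough, a partition $\la\vdash n$ with
$\la_1\le n^\theta$ is universal if and only if it is self-conjugate and is not a
square $(k^k)$.
\end{thm}

The exponent cannot be improved.

\begin{prop}\label{p:sharp}
For infinitely many~$n$, there is a self-conjugate $\la\vdash n$ with
$\la_1\le n^{3/4}$ which is neither a square nor universal.
\end{prop}

As in~\cite{PPY}, a sequence of partitions is called \emph{Plancherel} if its
dimensions satisfy $f^\la\ge\sqrt{n!}\,e^{-O(\sqrt n)}$.

\begin{cor}\label{c:typical}
{\rm(i)} Among the self-conjugate partitions of~$n$, the proportion that are not
universal is at most $\exp\bigl(-n^{1/4-o(1)}\bigr)$.

{\rm(ii)} In every Plancherel sequence of self-conjugate partitions, all but
finitely many terms are universal.
\end{cor}

Theorem~\ref{t:main} also covers all large \emph{chopped squares}
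$(k^{k-1},k-1)$ and \emph{caret shapes}, the two other families of candidates
studied by Pak, Panova and Vallejo~\cite{PPV}.

\subsection{Square shapes}
For a partition~$\rho$, write $\rho[n]:=(n-|\rho|,\rho_1,\rho_2,\ldots)$. Let
$$\fX\,:=\,\bigl\{(1),\ (1^2),\ (1^4),\ (1^6),\ (2,1),\ (3,1)\bigr\}.$$
We call $\nu\vdash n$ \emph{exceptional} if $\nu$ or $\nu'$ equals $\rho[n]$ for
some $\rho\in\fX$.

\begin{thm}\label{t:square}
Let $\la=(k^k)$, where $k$ is large enough. Then $g(\la,\la,\nu)=0$ if and only
if $\nu$ is one of the twelve exceptional partitions of~$k^2$.
\end{thm}

The set $\fX$ was found by Ikenmeyer and Panova~\cite{IP}, who treated
partitions $\nu$ with few rows and a dominant first row. Two-row and three-row
partitions $\nu$ were treated in~\cite{PP} and~\cite{Zhao}, respectively.
Theorem~\ref{t:square} confirms, for large~$k$, a conjecture of Zhao~\cite{Zhao}.

\subsection{Multiplicities}
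When the first row has length $O(\sqrt n)$, the general upper bound
$g(\la,\la,\nu)\le f^\nu$ is tight up to an exponential factor, for every~$\nu$.

\begin{thm}\label{t:mult}
For every $a\ge1$ there is $C>0$ with the following property. Let $n$ be large
enough, and let $\la\vdash n$ be self-conjugate and not a square, with
$\la_1\le a\sqrt n$. Then
$$e^{-Cn}f^\nu\,\le\, g(\la,\la,\nu)\,\le\, f^\nu\qquad\text{for all }\ \nu\vdash n.$$
\end{thm}

For the staircases, this is a quantitative form of the Saxl conjecture.

\subsection{Structure of the paper}
Section~\ref{s:def} collects notation and the results we quote. The next three
sections develop the tools: an analytic estimate for partitions $\nu$ without
long rows or columns (Section~\ref{s:core}), a rule for gluing tensor squares
(Section~\ref{s:glue}), and positivity for nearly rectangular shapes
(Section~\ref{s:strips}).

The proof then proceeds by deletion. We repeatedly delete the same set of rows
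and columns from~$\la$, and pay for it with short columns or short rows
of~$\nu$. When the Durfee square of $\nu$ is large, this ends in the range of
the analytic estimate (Section~\ref{s:large}). The remaining case is in
Section~\ref{s:small}, where we also finish the proofs of all the results above.
Section~\ref{s:fin} contains final remarks and open problems.

\section{Definitions, notation and background results}\label{s:def}

\subsection{Partitions}
We identify partitions with Young diagrams. Let $\ell(\la)$ be the number of
rows, let $d(\la)$ be the side of the Durfee square, and let
$L(\la):=\max\{\la_1,\ell(\la)\}$. The columns of $\al+\be$ are those of $\al$
together with those of~$\be$. The rows of $\al\cup\be$ are those of $\al$
together with those of~$\be$. We write $V_\la$ for the Specht module, $f^\la$ for
its dimension, and $c^\nu_{\ka,\pi}$ for the Littlewood--Richardson (LR--)
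coefficients.

\subsection{Tensor squares}\label{ss:def-kron}
Let $\Phi(\la):=\{\nu: g(\la,\la,\nu)>0\}$. Then $\Phi(\la')=\Phi(\la)$ and
$(n)\in\Phi(\la)$, while $(1^n)\in\Phi(\la)$ if and only if $\la=\la'$. In that
case $g(\la,\la,\nu)=g(\la,\la,\nu')$, and $\la\in\Phi(\la)$ by a theorem of
Bessenrodt and Behns~\cite{BB}.

The \emph{semigroup property}~\cite{CHM}, in its monotone form~\cite{Man}, gives
\begin{equation}\label{eq:mono}
g(\al+\be,\al+\be,\ka+\pi)\,\ge\, g(\al,\al,\ka)\qquad\text{for all }\ \pi\in\Phi(\be).
\end{equation}
By conjugation, the same holds with $\al\cup\be$ in place of $\al+\be$. Thus
\begin{equation}\label{eq:semi}
\Phi(\al)+\Phi(\be)\,\subseteq\,\Phi(\al+\be)\cap\Phi(\al\cup\be).
\end{equation}
We say that $\al$ is a \emph{pattern} of $\la\vdash n$ if it is obtained by
deleting some rows and some columns. Pairing the deleted parts with one-row
partitions in~\eqref{eq:semi}, we get
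\begin{equation}\label{eq:pattern}
\rho[\,|\al|\,]\in\Phi(\al)\ \ \Longrightarrow\ \ \rho[n]\in\Phi(\la).
\end{equation}

\begin{thm}[Ikenmeyer--Panova \cite{IP}]\label{t:IP}
Fix a partition~$\rho$. For all $t$ large enough, we have
$\rho[t^2]\in\Phi(t^t)$ if and only if $\rho\notin\fX$.
\end{thm}

\subsection{Subset sums}\label{ss:def-sums}
Every $q$ integers contain a nonempty subset with sum divisible by~$q$. Every
$2q-1$ integers contain such a subset of size exactly~$q$, by the
\emph{Erd\H os--Ginzburg--Ziv theorem}~\cite{EGZ}. The \emph{Erd\H os--Graham
bound} on Frobenius numbers~\cite{EG} implies that for a finite set $S$ of
positive integers, every multiple of $\gcd S$ which exceeds $2(\max S)^2/|S|$ is a
sum of elements of~$S$, with repetitions allowed. The next fact is also well
known, cf.~\cite{Lam}.

\begin{lemma}\label{l:lambert}
Suppose that a multiset of integers in $[1,X]$ and a multiset of integers in
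$[1,Y]$ have the same sum. Then they can be split into pairs of submultisets,
such that in each pair the two sums are equal and at most~$XY$.
\end{lemma}

\begin{proof}
If the common sum exceeds $XY$, list $Y$ elements of the first multiset and $X$
elements of the second. By symmetry, assume that the sum of the first list is at
most that of the second. For each of the $Y+1$ partial sums of the first list,
some partial sum of the second exceeds it by an amount in $[0,Y-1]$. Two of
these amounts coincide, which gives one pair. Now use induction.
\end{proof}

\section{Shapes without long rows or columns}\label{s:core}

In this section we prove the base case of our induction. For three Plancherel
shapes, three staircases or three squares, a precise asymptotic formula was given
by Slonim~\cite{Slo1}. We need only a rough bound, but for arbitrary shapes.

\begin{prop}\label{p:core}
There is a universal constant $0<c<1$, such that for all $\la,\nu\vdash n$ with
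$L(\la)^2L(\nu)\le c\,n^2$, we have
$$g(\la,\la,\nu)\,\ge\,\frac{e^{-n}}{8}\cdot\frac{(f^\la)^2f^\nu}{n!}\,>\,0.$$
\end{prop}

\subsection{Zeros of Schur functions}
For $\la\vdash n$, define
$$F_\la(p_2,p_3,\ldots)\,:=\,\sum_{w\in S_n}\frac{\chi^\la(w)}{f^\la}\,\prod_{k\ge2}p_k^{m_k(w)},$$
where $m_k(w)$ is the number of $k$-cycles of~$w$. This is the Schur function
$s_\la$ in power sum coordinates at $p_1=1$, normalized so that $F_\la(0)=1$.

\begin{lemma}\label{l:zeros}
There is a universal constant $y_0>0$ with the following property. Let
$L=\la_1+\ell(\la)$, and suppose $|p_k|\le L^{1-k}$ for all $k\ge2$. Then
$F(y):=F_\la(p_2y^2,p_3y^3,\ldots)$ has no zeros in the disk $|y|\le y_0$.
\end{lemma}

\begin{proof}
Let $x=1/y$, and define
$\sum_l h_l(x)z^l:=\exp\bigl(xz+\sum_{k\ge2}p_kz^k/k\bigr)$. Then $h_l'=h_{l-1}$.
By the Jacobi--Trudi identity, $x^nF(y)$ is a nonzero constant multiple of the
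Wronskian $\mathrm{Wr}(h_{l_1},\ldots,h_{l_N})$, where $N=\ell(\la)\le L$, and
$l_i=\la_i+N-i$ are distinct integers in $[0,L]$.

\smallskip
\emph{One row.} Write $h_l=x^lP_l(y)/l!$. Then $P_l(y)=\sum_j a_j(l)_j\,y^j$,
where $(l)_j$ is the falling factorial, and the $a_j$ do not depend on~$l$.
Newton's identity gives
$$P_l\,=\,P_{l-1}+\sum_{k=2}^l p_k\,y^k\,(l-1)_{k-1}\,P_{l-k}.$$
For $l\le L$ and $|y|\le1/4$, we obtain $|P_l/P_{l-1}-1|\le1/2$ by induction,
since $\sum_{k\ge2}4^{-k}2^{k-1}\le1/2$. Hence $|\log P_l|\le L$ in this disk.

We extend this bound to complex~$l$. Let $\|\cdot\|$ be the supremum norm on
the disk $|l|\le2L$. Formally, $\log P_l=\sum_{j\ge1}\xi_j(l)\,y^j$, where $\xi_j$ is
a polynomial of degree at most~$j$. By Cauchy's estimate, $|\xi_j|\le 4^jL$ at
$0,1,\ldots,L$. For $j\le L$, Lagrange interpolation at the nodes
$i\lfloor L/j\rfloor$, $0\le i\le j$, gives
$$\|\xi_j\|\,\le\,4^jL\cdot(12j)^j/j!\,\le\,132^jL.$$
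Thus $\xi:=\sum_{j\le L}\xi_j\,y^j$ satisfies $\|\xi\|\le L$ for $|y|\le1/264$. Let
$P(l,y)$ be the Taylor polynomial of $e^\xi$ of degree $L$ in~$y$. It equals
$P_l(y)$ for $l=0,\ldots,L$. For $|y|\le y_1:=1/(20\cdot264)$, we have
$\|P-e^\xi\|\le e^L20^{-L}/19\le e^{-L}/19$. Therefore $\Lambda_0:=\log P$ is
holomorphic for $|l|\le 2L$, $|y|\le y_1$, and $\|\Lambda_0\|\le2L$ there.

\smallskip
\emph{Elimination.} We have
$\mathrm{Wr}(f_1,\ldots,f_N)=f_1\,\mathrm{Wr}(\tilde f_2,\ldots,\tilde f_N)$, where
$\tilde f=f'-(f_1'/f_1)f$. Define formal power series in~$y$, with coefficients
holomorphic in~$l$, by
$$u_s:=y\,\partial_y\Lambda_s,\qquad
\Lambda_{s+1}:=\Lambda_s+\log\left(1-\frac{u_s(l,y)-u_s(l_{s+1},y)}{l-l_{s+1}}\right).$$
After $s$ eliminations, the function $h_{l_i}$, $i>s$, turns into a nonzero
constant times $x^{l_i-s}\exp\Lambda_s(l_i,y)$. Hence
\begin{equation}\label{eq:F-exp}
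F(y)\,=\,\exp\,\sum_{s=0}^{N-1}\Lambda_s(l_{s+1},y).
\end{equation}

Write $\preceq$ for coefficientwise inequality, and let
$U_s(y):=\frac2L\sum_j\|[y^j]u_s\|\,y^j$. By the maximum principle, the norms of
the coefficients of the divided difference above are bounded by the coefficients
of~$U_s$. Therefore
$$U_0\,\preceq\,4\sum_{j\ge1}j\,(y/y_1)^j,\qquad
U_{s+1}\,\preceq\,U_s+\frac2L\cdot\frac{y\,U_s'}{1-U_s}\,.$$
Let $V(t,y)$ be the formal solution of $V=U_0\bigl(y\,e^{2t/(1-V)}\bigr)$, obtained
by iteration from $V=0$. Its coefficients are nonnegative, $V(0,y)=U_0(y)$, and
implicit differentiation gives $V_t=2yV_y/(1-V)$. Since
$V(t+1/L,y)\succeq V(t,y)+V_t(t,y)/L$, we obtain by induction
$$U_s(y)\,\preceq\, V(s/L,y)\,\preceq\, V(1,y)\qquad\text{for }\ s\le N.$$
Choose a universal $0<y_0<y_1$ such that $U_0(e^4y_0)\le1/2$. All the iterates at
$(t,y)=(1,y_0)$ are then at most~$1/2$, so $U_s(y_0)\le1/2$. Thus all the series
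$\Lambda_s$ converge for $|y|\le y_0$, and \eqref{eq:F-exp} implies the result.
\end{proof}

\subsection{Proof of Proposition~\ref{p:core}}
Here $C$ denotes universal constants, not always the same. For
$k_1,\ldots,k_r\ge2$ with sum $s\le n$, let
$\Sigma_\la(k_1,\ldots,k_r):=(n)_s\,\chi^\la(w)/f^\la$, where $k_1,\ldots,k_r$ are the
lengths of the nontrivial cycles of~$w$. Let $\Sigma_\la:=0$ for $s>n$. Then
$$F_\la\,=\,\sum_{r\ge0}\frac1{r!}\sum_{k_1,\ldots,k_r}\Sigma_\la(k_1,\ldots,k_r)\prod_i\frac{p_{k_i}}{k_i}\,.$$
Define the \emph{cumulants} $\ka_\la(k_1,\ldots,k_r)$ by the same expansion of
$\log F_\la$. Thus $\Sigma_\la$ is the sum, over the set partitions of
$\{1,\ldots,r\}$, of the product of the cumulants of the blocks.

The polynomial $F(y)$ in Lemma~\ref{l:zeros} has degree at most~$n$. Factoring
it, we get $|\log F(y_0/2)|\le n$. In other words, $|\log F_\la|\le n$ on the
polydisk $|p_k|\le(y_0/2)^kL^{1-k}$. Cauchy's estimate now gives
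\begin{equation}\label{eq:cum}
|\ka_\la(k_1,\ldots,k_r)|\,\le\, n\,r!\,\bigl(C\,L(\la)\bigr)^{s-r}.
\end{equation}
The same bound holds for~$\nu$. Consider the polynomial
$$G(\tau)=\sum_{s=0}^nG_s\tau^s\,:=\,\sum_{r\ge0}\frac1{r!}\sum_{k_1,\ldots,k_r}
\bigl(\Sigma_\la^2\,\Sigma_\nu\bigr)(k_1,\ldots,k_r)\,\prod_i\frac{(\tau/n^2)^{k_i}}{k_i}\,.$$
Let $X,Y$ be independent random variables with density $x^ne^{-x}/n!$ on
$(0,\infty)$, and let $T:=n^2/(XY)$. Since $\EE X^{-s}=1/(n)_s$, the character
formula for Kronecker coefficients reads
\begin{equation}\label{eq:gamma}
\frac{n!\;g(\la,\la,\nu)}{(f^\la)^2f^\nu}\,=\,\sum_{s=0}^nG_s\,\frac{n^{2s}}{(n)_s^2}\,=\,\EE\,G(T).
\end{equation}

Expand the three factors $\Sigma$ in cumulants. By the exponential formula,
$\log G$ is obtained by keeping only the triples of set partitions whose join has
one block. If these set partitions have $a_1,a_2,a_3$ blocks, then
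$a_1+a_2+a_3\le2r+1$. The sum of $\prod_B|B|!$ over the set partitions with $a$
blocks $B$ equals $\binom{r-1}{a-1}r!/a!\le2^rr!/a!$. For $r\le n$, the factors
$n\,|B|!$ from~\eqref{eq:cum} therefore contribute at most
$$8^r\,r!^3\sum_{a\le2r+1}\frac{(3n)^a}{a!}\ \le\ 8^r\,r!^3\,(2r+2)\,\frac{(3n)^{2r+1}}{(2r+1)!}\ \le\ C^r\,r!\,n^{2r+1}.$$
There are at most $2^s$ compositions of~$s$, and $r\le s/2$. Hence, for $s\le n$
and $c$ small enough,
$$\bigl|[\tau^s]\log G\bigr|\ \le\ 2^sn\,\max_{r\le s/2}\,C^r\,(Cc)^{s-r}\ \le\ n\,(2\cdot10^5)^{-s}.$$
Let $\Psi$ be the Taylor polynomial of $\log G$ of degree~$n$. It has real
coefficients, and $|\Psi|\le n$ for $|\tau|\le10^5$. The coefficients of $e^\Psi$ are
thus bounded by $e^n10^{-5s}$, and $G$ is the Taylor polynomial of $e^\Psi$ of
degree~$n$. It follows that
$$G(\tau)\,\ge\, e^{-n}-e^n\sum_{s>n}100^{-s}\,\ge\,e^{-n}/2\qquad\text{for }\ 0\le\tau\le10^3.$$
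Since $\EE\,T^n\le e^{2n}$, we have $\mathbb P(T>10^3)\le1/2$, and
$$\EE\bigl[\,|G(T)|\,;\,T>10^3\,\bigr]\ \le\ \sum_{s=0}^ne^n\,10^{-5s}\,10^{3(s-n)}\,e^{2n}\ \le\ 2\left(\frac{e^3}{10^3}\right)^n\le\ \frac{e^{-n}}8\,.$$
Thus \eqref{eq:gamma} is at least $e^{-n}/4-e^{-n}/8$, as desired. \qed

\section{Gluing with Littlewood--Richardson coefficients}\label{s:glue}

The semigroup property produces only the top constituent of an induced product.
We show that a drop in the row lengths produces all of them.

\begin{lemma}\label{l:glue}
Let $\al^1,\al^2$ be partitions with exactly $a$ rows, all of length at
least~$\be_1$, and let $\la=(\al^1+\al^2)\cup\be$. Suppose that
$\ka\in\Phi(\al^1)+\Phi(\al^2)$, $\pi\in\Phi(\be)$ and $c^\nu_{\ka,\pi}>0$. Then
$\nu\in\Phi(\la)$.
\end{lemma}

\begin{proof}
Let $E$ be a vector space with basis $e_1,\ldots,e_n$, where $n=|\la|$. For a set
partition $\cC$ of a set~$S$, let $v_\cC\in E^{\otimes S}$ be the tensor product,
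over its blocks~$B$, of the alternating tensors
$e_1\wedge\cdots\wedge e_{|B|}\in E^{\otimes B}$. This \emph{polytabloid} is defined
up to sign. We say that $\cC$ has shape $\mu$ if its block sizes are the column
lengths of~$\mu$. The polytabloids of shape $\mu$ span a copy of~$V_\mu$.

The module generated by $w\in(E\otimes E)^{\otimes S}$ contains $V_\mu$ if and only
if, for some $\cE$ of shape~$\mu$, the image of $w\otimes v_\cE$ in the symmetric
algebra of $E^{\otimes3}$ is nonzero. For a disjoint union of two sets these images
multiply, and the symmetric algebra has no zero divisors.

Write $\ka=\ka^1+\ka^2$, with $\ka^i\in\Phi(\al^i)$. On disjoint sets
$S^1,S^2,S^3$, choose pairs of set partitions $(\cC^i,\cD^i)$ of shapes
$\al^1,\al^2,\be$, such that the modules generated by
$w_i=v_{\cC^i}\otimes v_{\cD^i}$ contain $V_{\ka^1},V_{\ka^2},V_\pi$, respectively.
By the previous paragraph, the module generated by $w_1\otimes w_2$
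contains~$V_\ka$.

Merge the $\be_1$ blocks of $\cC^3$ with distinct blocks of $\cC^1$ of size~$a$.
Together with the other blocks of $\cC^1$ and~$\cC^2$, this gives a set partition
$\cC$ of shape~$\la$. Define $\cD$ similarly, but merge the blocks of $\cD^3$ with
blocks of~$\cD^2$.

Let $E'=\langle e_1,\ldots,e_a\rangle$ and $E''=\langle e_{a+1},\ldots,e_n\rangle$.
Apply to $v_\cC\otimes v_\cD$, in every position, the coordinate projection
$$E\otimes E\ \longrightarrow\ (E'\otimes E')\oplus(E''\otimes E'').$$
This map is $S_n$-equivariant. Its target is a direct sum over the sets $T$ of
positions which carry $E''\otimes E''$, and only sets with $|T|=|\be|$ can occur. A
position in $S^1$ lies in a block of $\cD$ of size at most~$a$, so it is not
in~$T$. The same is true for a position in~$S^2$, because of~$\cC$. Hence $T=S^3$,
and the image is $\pm\,w_1\otimes w_2\otimes w_3$, with the letters of $w_3$ shifted
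by~$a$.

A vector in one summand generates the module induced from the stabilizer of this
summand. Therefore, a subquotient of $V_\la\otimes V_\la$ contains
$\mathrm{Ind}\,(V_\ka\boxtimes V_\pi)$.
\end{proof}

\section{Nearly rectangular shapes}\label{s:strips}

\subsection{Long columns}
Let $c$ be as in Proposition~\ref{p:core}. Fix an integer $C_0\ge64/c$, and let
$R:=4C_0^2$.

\begin{lemma}\label{l:long}
Let $b>R$ and $k,m\ge C_0\sqrt b$ be integers. Let $\al$ have $k$ rows, all of
length in $[m,2m]$. Then $\Phi(\al)$ contains every $\nu\vdash|\al|$ whose column
lengths lie in $[b/2,2b]$.
\end{lemma}

\begin{proof}
Let $a=\min\{k,m\}$. If $k\ge m$, replace $\al$ by $\al'$ and call each column a
\emph{bundle}. If $k<m$, form one bundle for each column of length~$k$, and add each
shorter column to a different bundle. In both cases there are at least $a$
bundles. Each has at most two columns, and size in $[a,2a]$.

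Apply Lemma~\ref{l:lambert} to the bundles and the columns of~$\nu$. Merging the
resulting pairs, write $\al=\sum\al^i$ and $\nu=\sum\nu^i$, where
$s_i:=|\al^i|=|\nu^i|$ lies in $[a^2,2a^2+4ab]$. Then $L(\al^i)\le2s_i/a$, and
$$L(\nu^i)\,\le\,\max\{2b,\ 4a^2/b+8a\}\,\le\, c\,a^2/4.$$
Thus $\nu^i\in\Phi(\al^i)$ by Proposition~\ref{p:core}, and \eqref{eq:semi} implies
the result.
\end{proof}

\begin{lemma}\label{l:long-tail}
Let $b,k,m$ be as above, $1\le u\le C_0\sqrt b$ and $H\ge k$. Let $\al$ consist of
$k$ rows of length in $[m+u,2m+u]$, and $H$ rows of length~$u$. Then $\Phi(\al)$
contains every $\nu\vdash|\al|$ which has at least $k+H+2u^2$ columns, all of length
in $[b,2b]$.
\end{lemma}

\begin{proof}
We have $\al'=(\al^1+\al^2)\cup\be$, where $\al^1,\al^2$ are rectangles with $u$
rows, of widths $\lfloor(k+H)/2\rfloor$ and $\lceil(k+H)/2\rceil$. Here $\be_1=k$,
and $\be'$ is as in Lemma~\ref{l:long}. Cut each $\al^i$ into squares $(u^u)$ and a
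remainder of size less than~$u^2$. Since $(u^u)\in\Phi(u^u)$, we obtain
$\ka\in\Phi(\al^1)+\Phi(\al^2)$ with at most $u\le b/2$ rows and at most $k+H+2u^2$
columns.

Let $N=\nu_1$, and define $\pi$ by $\pi'_j=\nu'_j-\ka'_{N+1-j}$. Then $\pi'$ is the
sum of the highest weights of the $\GL_N$-module indexed by $\nu'$ and the dual of
the one indexed by~$\ka'$. Hence $c^\nu_{\ka,\pi}=c^{\nu'}_{\ka',\pi'}>0$. We have
$\pi\in\Phi(\be)$ by Lemma~\ref{l:long}, and Lemma~\ref{l:glue} applies.
\end{proof}

\subsection{Short columns}
When the columns of $\nu$ have bounded length, we replace
Proposition~\ref{p:core} by invariant theory.

\begin{lemma}\label{l:git}
For every $b\ge2$ there is $t_0(b)$ with the following property. Fix
$t\ge t_0(b)$ and partitions $\ga,\rho$ with at most $t$ rows. If
$\al=\ga+(i^t)$ and $\nu=\rho+(j^b)$ have the same size, and this size is large
enough, then $\nu\in\Phi(\al)$.
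\end{lemma}

\begin{proof}
For $t$ large, there are $t$ points of $\mathbb P^{b-1}$ in general linear position
which have no nontrivial projective symmetry. Indeed, such a symmetry fixes at
most $b$ of the points, so the symmetric configurations form a family of dimension
at most $b^2+(b-1)(t+b)/2<(b-1)t$. Represent the points by linear forms
$l_1,\ldots,l_t$ on~$\cc^b$.

Let $G=\SL_t\times\SL_t$ act on the space $M$ of $t\times t$ matrices by
$X\mapsto gXh^T$. Let $D\subset M$ be the subspace of diagonal matrices, and let
$U=\{\mathrm{diag}(l_1(x),\ldots,l_t(x)):x\in\cc^b\}\subset D$.

All Pl\"ucker coordinates of $U$ in $D$ are nonzero. Hence the norm of the
Pl\"ucker vector attains a minimum on its orbit under the diagonal torus
of~$\SL_t$. Rescale the $l_i$ to reach this minimum. For an orthonormal basis
$X_1,\ldots,X_b$ of~$U$, the diagonal matrix $\sum X_iX_i^*$ is then scalar. This
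means that the moment map of $G$ vanishes at the Pl\"ucker vector, so its $G$-orbit is
closed by the Kempf--Ness theorem~\cite{KN}. Therefore, on the Grassmannian
$\mathrm{Gr}(b,M)$, there is an invariant section $f$ of some $\cO(N)$, $N\ge1$, such that
$GU$ is a closed subset of the affine variety $\{f\ne0\}$.

Suppose $(g,h)$ stabilizes~$U$. It preserves $\det|_U=l_1\cdots l_t$, so it acts on
$U$ by a scalar~$z$, with $z^t=1$. Then $g$ commutes with $XY^{-1}$ for generic
$X,Y\in U$, and this matrix has distinct eigenvalues. Thus $g$ is diagonal and
$h=zg^{-1}$. In particular, $(g,h)$ acts on $D$ by~$z$, and preserves the
off-diagonal complement of~$D$.

Write $\mathbb S_\mu$ for the Schur functors. Let $\cE_j$ be the equivariant vector
bundle on $\mathrm{Gr}(b,M)$ whose fiber at $W$ is
$$\mathbb S_{(\nu_1,\ldots,\nu_b)}W^*\,\otimes\,\mathbb S_{(\nu_{b+1},\ldots,\nu_t)}(M/W)^*\,\otimes\,
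\mathbb S_\ga\cc^t\otimes\mathbb S_\ga\cc^t .$$
Then $\cE_j=\cE_0\otimes\cO(j)$. By the Borel--Weil theorem (see
e.g.~\cite[\S4.1]{Wey}), its space of sections is
$\mathbb S_\nu M^*\otimes\mathbb S_\ga\cc^t\otimes\mathbb S_\ga\cc^t$. The $G$-invariants of
this space have dimension $g(\al,\al,\nu)$.

The second factor of the fiber at $U$ contains the nonzero subspace
$\mathbb S_{(\nu_{b+1},\ldots,\nu_t)}(D/U)^*$. Take a nonzero vector in it, any nonzero vector in
the first factor, and highest weight vectors in the last two. The stabilizer of
$U$ acts on their product by $z^{|\ga|-|\nu|}=1$. So $\cE_j$ has a nonzero invariant
section over~$GU$. Since $G$ is reductive, it extends to an invariant section over
$\{f\ne0\}$. Multiplying by~$f^r$, we get a nonzero invariant global section of
$\cE_{j+rN}$, for all large~$r$. It remains to do this once for each residue of
$j$ modulo $N$ that occurs.
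\end{proof}

\begin{cor}\label{c:git}
Let $b\ge2$ and $t\ge t_0(b)$. There is $\ve>0$ with the following property. Let
$\al,\nu\vdash s$ have at most $t$ rows, where $s\ge1/\ve$. Suppose that all but
$\ve s$ columns of $\al$ have length~$t$, and all but $\ve s$ columns of $\nu$ have
length~$b$. Then $\nu\in\Phi(\al)$.
\end{cor}

\begin{proof}
Call the columns of the stated lengths \emph{regular}. Separately in $\al$ and
in~$\nu$, split the irregular columns into packets of at most $tb$ columns with
size divisible by~$tb$, and a remainder of fewer than $tb$ columns. There are
finitely many possible packets. By Lemma~\ref{l:git}, each can be completed by a
bounded number of regular columns of $\al$ and $\nu$ to a pair
$\nu^i\in\Phi(\al^i)$. For $\ve$ small, these pairs have total size at most~$s/2$.
What is left has boundedly many irregular columns, so Lemma~\ref{l:git} applies to
it as well. Now use~\eqref{eq:semi}.
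\end{proof}

\begin{lemma}\label{l:short}
For every $h$ there is $\de=\de(h)\in(0,1)$ with the following property. Let
$\al$ have $k$ rows of length in $[m,(1+\de)m]$, where $k,m\ge1/\de$. Let $\be$ be a
possibly empty partition with $\be_1\le m/3$ and $|\be|\le\de km$. Suppose that
$\nu\vdash|\al|+|\be|$ has at most $h$ rows, and all but $\de km$ of its columns
have the same length $b\ge2$. Then $\nu\in\Phi(\al\cup\be)$.
\end{lemma}

\begin{proof}
First, let $\be$ be empty. Fix a multiple $q$ of $b$ with $q\ge\max\{h,t_0(b)\}$. By
the Erd\H os--Ginzburg--Ziv theorem, $\al=\al^1\cup\cdots\cup\al^r$, where each
$\al^i$ has between $q$ and $2q$ rows, and $b$ divides $|\al^i|$ for $i<r$. Split the
columns of $\nu$ of length $\ne b$ into packets of at most $b$ columns with size
divisible by~$b$, and a remainder of fewer than $b$ columns. Distribute the packets
evenly among the~$\al^i$, and give the remainder to~$\al^r$. Each $\al^i$ receives at
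most $b(2q\de m+2)$ columns. Adding columns of length~$b$, we obtain
$\nu=\sum\nu^i$ with $|\nu^i|=|\al^i|\ge m$. For $\de$ small,
Corollary~\ref{c:git} applies to every pair, and \eqref{eq:semi} gives the result.

In general, let $\ka$ be obtained from $\nu$ by shortening its last $|\be|$ columns
of length $b$ by one box. Then $c^\nu_{\ka,(|\be|)}=1$ by Pieri's rule. Write
$\al=\al^1+\al^2$, where $\al^1=(m_1^k)$ and $m_1\in[m/3,m/2]$ is divisible by~$b$.
Write $\ka=\ka^1+\ka^2$, where $\ka^1\vdash km_1$ is a rectangle with $b$ rows. After
decreasing~$\de$, all this is possible, and the first case gives
$\ka^i\in\Phi(\al^i)$. Now apply Lemma~\ref{l:glue}, with $\pi=(|\be|)$.
\end{proof}

\section{Large Durfee square}\label{s:large}

Fix $\theta=3/4-\eta$. Without loss of generality, $0<\eta<1/8$. We call
$\la\vdash n$ \emph{admissible} if $\la=\la'$ and $\la_1\le n^\theta$. In this case
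$d(\la)\ge n/(2\la_1)\ge n^{1/4+\eta}/2$.

\subsection{Symmetric deletion}
Let $\la=\la'$ and $d=d(\la)$. An \emph{index} $i\le\la_1$ is called \emph{inner} if
$i\le d$, and \emph{outer} otherwise. Its \emph{length} is~$\la_i$. We say that $i$
\emph{meets} $j$ if $(i,j)\in\la$. Two inner indices always meet, and two outer
indices never do. A \emph{$q$-set} is a set of $q$ indices whose total length is
divisible by~$q$. Every $2q$ indices contain a $q$-set.

For a set $K$ of indices, let $\la\setminus K$ be obtained by deleting the rows and
the columns in~$K$. This partition is self-conjugate, its first row is at most
$\la_1-|K|$, and the surviving indices remain inner or outer. Let $\al_K$ consist of
the rows of $\la$ in~$K$, and let $\be_K$ be $\al_K$ with the columns in $K$ deleted.
Then $\la=\al_K\cup\bigl((\la\setminus K)+\be_K'\bigr)$. By~\eqref{eq:mono},
\begin{equation}\label{eq:delete}
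g(\la,\la,\nu+\ka+\pi)\,\ge\, g(\la\setminus K,\la\setminus K,\nu)
\qquad\text{for all }\ \ka\in\Phi(\al_K),\ \pi\in\Phi(\be_K).
\end{equation}

\subsection{Choosing rows and columns}

\begin{lemma}\label{l:rows}
Fix $\de>0$, and let $\la=\la'\vdash n$. There is an integer $m$ with
$n/(8\la_1)\le m\le4\sqrt n$, and a set $W$ of $\Omega\bigl(n/(m\log n)\bigr)$
indices with lengths in $[m,(1+\de/2)m]$, such that either all indices in $W$ are
outer, or $d\ge\sqrt n/2$ and $W\subset(d/2,d]$.
\end{lemma}

\begin{proof}
If $d\ge\sqrt n/2$, the indices in $(d/2,d]$ have lengths in
$[\sqrt n/2,4\sqrt n]$. Otherwise the outer indices have total length at least
$3n/8$, of which at least $n/4$ comes from lengths in $[n/(8\la_1),\sqrt n]$. In both
cases, use the pigeonhole principle.
\end{proof}

\begin{lemma}\label{l:cols}
Let $n$ be large, and let $\nu\vdash n$ satisfy $\nu_1\ge c\,n^{1/2+2\eta}$. There are
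positive integers $b=O(n^{1/2-2\eta})$ and $q\le2b$ with the following property. Let
$$A\,:=\,b\,n^{1/2+\eta/2}.$$
Then any two multiples of $q$ in $(8b^2,3A]$ are the sizes of two disjoint sets of
columns, taken among the last $\nu_1/2$ columns of~$\nu$. These columns have length
in $[b,2b]$, and have length exactly $b$ if $b\le R$.
\end{lemma}

\begin{proof}
The last $\nu_1/2$ columns have length at most $2n/\nu_1$. Split the lengths and
their multiplicities into dyadic ranges. We find $b\le 2n/\nu_1$ and a set $S\subset[b,2b)$ of
lengths, each occurring at least $\mu$ times, with $\mu|S|=\Omega(\nu_1/\log^2n)$. If
$b\le R$, keep one element of $S$ and rename it~$b$. In all cases
$\mu|S|\ge n^{1/2+\eta}$. Let $q=\gcd S$ and $F=8b^2/|S|$.

Set aside half of the columns of each length in~$S$. The other columns have total
size at least $b\mu|S|/3>6A$. For each of the two targets, use them until the
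remaining amount lies in $(F,F+2b]$. By the Erd\H os--Graham bound, this amount is a
sum of elements of~$S$. The number of summands is at most $10b/|S|=o(\mu)$, so they
can be taken from the columns set aside.
\end{proof}

\subsection{The inductive step}

\begin{prop}\label{p:step}
There is $n_0=n_0(\eta)$ with the following property. Let $\la\vdash n\ge n_0$ be
admissible, and let $\nu\vdash n$ satisfy $\nu_1\ge c\,n^{1/2+2\eta}$. Then there are
partitions $\tilde\la,\tilde\nu$ of the same smaller size, such that $\tilde\la$ is
admissible, $d(\tilde\nu)=d(\nu)$, and
$g(\la,\la,\nu)\ge g(\tilde\la,\tilde\la,\tilde\nu)$.
\end{prop}

\begin{proof}
Let $L=\la_1$ and $\de=\de(R)$, and take $b,q,A$ from Lemma~\ref{l:cols}. Since
$\nu_1/2\ge\sqrt n$, deleting the columns in that lemma does not change~$d(\nu)$.
By~\eqref{eq:delete}, it suffices to find a set $K$ such that:
\begin{itemize}
\item[(i)] $|\al_K|$ and $|\be_K|$ are multiples of $q$ in $(8b^2,3A]$;
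\item[(ii)] $\Phi(\al_K)$ and $\Phi(\be_K)$ contain all partitions of the right size
with column lengths as in Lemma~\ref{l:cols};
\item[(iii)] $\la\setminus K$ is admissible.
\end{itemize}
Note that $b^2=o(A)$ and $A=O(n^{1-3\eta/2})$, and that (ii) is trivial for $b=1$.
Since $1-x\le(1-1.2x)^\theta$ for small $x\ge0$, condition (iii) holds whenever
\begin{equation}\label{eq:adm}
|K|=o(L)\qquad\text{and}\qquad|\al_K|\le0.6\,|K|\,n/L.
\end{equation}
Let $u_0=1/\de$ if $b\le R$, and $u_0=C_0\sqrt b$ otherwise. Thus
$u_0=O(n^{1/4-\eta})$. Call an index \emph{short} if its length is less than~$u_0$.
Short indices are outer.

Take $m,W$ from Lemma~\ref{l:rows}. Let $K_1\subset W$ be a disjoint union of
$q$-sets, with $k:=|K_1|\in[A/m,A/m+q]$. It exists because $q=o(A/m)$ and
$A/m=o(|W|)$. We have $u_0=o(k)$ and $u_0=o(m)$. If $W$ is inner, then also $k=o(m)$.
No short index meets~$W$.

\smallskip
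\emph{Case 1: $L\le n^\theta/2$.} Take $K=K_1$. Then $\be_K$ is either $\al_K$, or
$\al_K$ with every row shortened by~$k$. This gives~(i). In both shapes the row
lengths are within a factor $1+\de$ of each other. So (ii) follows from
Lemma~\ref{l:long} if $b>R$, and from Lemma~\ref{l:short} if $b\le R$. We delete
$o(n)$ boxes, so (iii) holds.

\smallskip
From now on $L>n^\theta/2$, so $d=o(L)$ and $n/L<2n^{1/4+\eta}$. The outer indices
have total length at most $n/2$. Hence at least $L/10$ of them have length at most
$0.6\,n/L$, and one of the next two cases occurs.

\smallskip
\emph{Case 2: at least $L/20$ outer indices have length in $[u_0,\,0.6\,n/L]$.}
Among them, $\Omega(L/\log n)$ have lengths within a factor $1+\de$ of each other.
Let $K$ be a disjoint union of $q$-sets of these, with
$|K|\sim b\,n^{1/4-\eta/2}=O(n^{3/4-5\eta/2})$. Then \eqref{eq:adm} holds,
$\be_K=\al_K$, and
$$8b^2\,<\,|K|\,u_0\,\le\,|\al_K|\,\le\,0.6\,|K|\,n/L\,\le\,3A.$$
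Since $|K|\ge u_0$, condition (ii) follows as in Case~1.

\smallskip
\emph{Case 3: at least $L/20$ indices are short.} Take $K=K_1\cup K_2$, where $K_2$
is a disjoint union of $q$-sets of short indices, with
$$H\,:=\,|K_2|\,\sim\, b\,n^{1/4}\,=\,o(L).$$
If $b<n^{1/4}$, we choose all indices in $K_2$ to have the same length~$u$. This is
possible, since then $H=O(\sqrt n)$ while $L/u_0=\Omega(n^{5/8-\eta})$.

We have $k=O(AL/n)=o(H)$, and the total length of $K_2$ is at most $Hu_0=o(A)$. Thus
$|\al_K|$ and $|\be_K|$ are multiples of $q$ in $[A/2,3A]$, which gives~(i). Since
$A/H\sim n^{1/4+\eta/2}=o(n/L)$, we also have~\eqref{eq:adm}. It remains to
check~(ii).

If $b\le R$, apply Lemma~\ref{l:short}, with $\be$ formed by the rows in~$K_2$. If
$R<b<n^{1/4}$, apply Lemma~\ref{l:long-tail}. Here $k+H+2u^2=O(\sqrt n)$, while the
partitions in~(ii) have at least $A/(4b)=n^{1/2+\eta/2}/4$ columns. Finally, let
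$b\ge n^{1/4}$. Then $m=O(H)$, so $L(\al_K)$ and $L(\be_K)$ are $O(H)$. The
partitions in~(ii) have at most $3n^{1/2+\eta/2}$ rows and columns. Since
$H^2\,n^{1/2+\eta/2}\sim A^2\,n^{-\eta/2}$, Proposition~\ref{p:core} applies.
\end{proof}

\begin{cor}\label{c:large}
Let $\la\vdash n$ be admissible. Then $\Phi(\la)$ contains every $\nu\vdash n$ with
$d(\nu)^2\ge n_0$.
\end{cor}

\begin{proof}
Use induction on~$n$, noting that $n\ge n_0$. If $L(\nu)\le c\,n^{1/2+2\eta}$, then
$L(\la)^2L(\nu)\le c\,n^2$, and Proposition~\ref{p:core} applies. Otherwise, apply
Proposition~\ref{p:step} to $\nu$ or to~$\nu'$.
\end{proof}

\section{Small Durfee square and proofs of the main results}\label{s:small}

\subsection{Moves}\label{ss:moves}
Fix~$h$, let $\de=\de(h)$, and fix a multiple $Q\ge1/\de$ of~$h!$. Let $\la=\la'$. We
call a set of indices $K=K_1\sqcup K_2$ \emph{removable} if $K_1\ne\varnothing$, both
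$K_1$ and $K_2$ are disjoint unions of $Q$-sets, and for some $m\ge2/\de$:
\begin{itemize}
\item the indices in $K_1$ have lengths in $[m,(1+\de/2)m]$, and either they are all
outer, or they are all inner and $|K_1|\le m/10$;
\item the indices in $K_2$ are outer, do not meet~$K_1$, have lengths at most $m/4$,
and have total length at most $\de m|K_1|/2$.
\end{itemize}
Then $Q$ divides $|\al_K|$ and $|\be_K|$. By Lemma~\ref{l:short}, both $\Phi(\al_K)$
and $\Phi(\be_K)$ contain a rectangle with $b$ rows, for every $b\le h$.

A \emph{move} replaces $\la$ by $\la\setminus K$, where $K$ is removable. Its
\emph{cost} is $|\al_K|+|\be_K|$. It is \emph{paid} by deleting from $\nu$ columns of
one length $b\le h$, or rows of one length $b\le h$, of this total size.
By~\eqref{eq:delete}, applied to $\nu$ or~$\nu'$, a move does not increase
$g(\la,\la,\nu)$.

\subsection{Non-exceptional partitions}

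\begin{prop}\label{p:small}
Fix $h\ge8$. Let $n$ be large enough, and let $\la\vdash n$ be admissible. Then
$\Phi(\la)$ contains every non-exceptional $\nu\vdash n$ with $d(\nu)\le h$.
\end{prop}

\begin{proof}
We apply a sequence of moves, and keep the names $\la,\nu,d$ for the current
objects. Let $s$ be the current size. The implied constants depend only on~$h$.

The columns of $\nu$ after the first $h$ have length at most~$h$, and so do the rows
after the first~$h$. Sort these columns and these rows by length into $2h$
\emph{classes}. The largest class has at least $(s-h^2)/(2h)$ boxes, so it can pay for
any move of cost~$o(s)$. We pay only from these classes, so the part of $\nu$ in the
$h\times h$ corner never changes.

\smallskip
\emph{Step 1: few outer indices.} Take $m,W$ from Lemma~\ref{l:rows}. Make one move
with $K_1\subset W$, where $m|K_1|\sim n^{0.9}$, and with $K_2$ consisting of all but
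$O(1)$ indices of length less than~$2/\de$. Their total length is $O(n^{3/4})$, so this
set is removable. The move changes $d$ by $o(d)$. It shortens only those outer rows
which are longer than~$d/2$, and these by~$o(d)$. So only $O(1)$ indices of length less
than $2/\de$ remain.

Next, remove single $Q$-sets of outer indices, as long as there is a removable one.
Each move costs $O(d)=o(s)$, and changes neither $d$ nor the other outer lengths.
At the end, the number of outer indices is $r=O(\log d)$.

\smallskip
\emph{Step 2: a nearly square shape.} The inner indices have lengths in $[d,d+r]$.
Call those of the most frequent length \emph{twins}. There are at least $d/(r+1)$
twins, and every index meets either all of them or none. Remove the other inner
indices in $Q$-sets, until $O(1)$ of them remain. Every outer index now has length
$O(1)$ or $d-O(1)$. Remove all but $O(1)$ of the latter in $Q$-sets. Remove all but
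$O(1)$ of the former in one move, with $K_1$ consisting of $Q$ twins. All these moves
cost $O(d)=o(s)$.

Now all but $O(1)$ indices are twins. Let $z$ be their length, so $z\to\infty$ as
$n\to\infty$. Every row has length $z+O(1)$ or $O(1)$, and $s=z^2+O(z)$. From now on,
every move deletes $Q$ twins. It decreases $z$ by~$Q$, and costs $2Qz-Q^2$. Thus the
cost drops by $2Q^2$ from one move to the next.

\smallskip
\emph{Step 3: the target.} Call the currently largest class \emph{major}, and the
other $2h-1$ classes \emph{minor}. Conjugating $\nu$ if necessary, assume that the
major class consists of columns, of length~$b$. We claim that for every $v$ there is
$Z(v)$, independent of~$n$, such that
\begin{equation}\label{eq:target}
\text{if every minor class has at most $v$ boxes and $z\ge Z(v)$, then $\nu\in\Phi(\la)$.}
\end{equation}
Indeed, in this case $\ell(\nu)$ and the number of columns of length $\ne b$ are at
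most $h+hv$. For $b\ge2$, the claim follows from Lemma~\ref{l:short}, with $h+hv$ in
place of~$h$. For $b=1$, we have $\nu=\rho[s]$, where $|\rho|$ is bounded in terms of $h$
and~$v$. If $\rho\in\fX$, then the $h\times h$ corner shows that the original partition
was exceptional. So $\rho\notin\fX$, and the claim follows from Theorem~\ref{t:IP}
and~\eqref{eq:pattern}.

We increase $Z(v)$ so that $Z(v)\ge v$, and so that for $z\ge Z(v)$ the following
hold: a set of $Q$ twins is removable, its cost exceeds $v_0:=4hQ^2$, and the major
class can pay for it whenever no minor class can.

\smallskip
\emph{Step 4: reaching the target.} Pay for each move from a minor class if
possible, and from the major class otherwise. Call a moment \emph{quiet} if no minor
class can pay. At the first quiet moment the major class is untouched, so $z$ is still
arbitrarily large. Record the sizes of the minor classes at this moment.

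At a quiet moment, every minor class is smaller than the cost. If it pays for one of
the next $2h$ moves, it is left with at most $v_0$ boxes, and never pays again. There
are only $2h-1$ minor classes. It follows that consecutive quiet moments are at most
$2h$ moves apart, and that every minor class has either its recorded size, or at most
$v_0$ boxes.

Define $v_{j+1}:=4Q\,Z(v_j)$. One of the $2h$ intervals $(v_j,v_{j+1}]$, $0\le j<2h$,
contains no recorded size. Stop at a quiet moment with $Z(v_j)\le z\le2Z(v_j)$. Such a
moment exists for $n$ large, since $Z(v_j)\ge2hQ$. Every minor class then has fewer than
$2Qz\le v_{j+1}$ boxes, and hence at most $v_j$ boxes. By~\eqref{eq:target}, the current
Kronecker coefficient is positive. So is the original one.
\end{proof}

\subsection{Exceptional partitions}

\begin{lemma}\label{l:exc}
Let $\la=\la'\vdash n$ be different from a square, with $d(\la)$ large enough. Then
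$\Phi(\la)$ contains all exceptional partitions.
\end{lemma}

\begin{proof}
It suffices to consider $\rho[n]$ for $\rho\in\fX$. Fix $t$ such that
Theorem~\ref{t:IP} holds for all partitions of size at most~$7$. Let $j\in[1,d]$ be the
length of the column $d+1$. If $j<d$, the rows $j+1,\ldots,d$ have length~$d$. If $j=d$,
the row $d+1$ has length~$d$.

Suppose $j>d/2$. Then $\al=(t^{t-1},t-1)$ is a pattern of~$\la$. Since $V_\al$ is the
restriction of $V_{(t^t)}$, the set $\Phi(\al)$ contains all partitions obtained by
removing a box from an element of $\Phi(t^t)$. The elements of $\fX$ are obtained by
removing a box from $(2),(1^3),(1^5),(1^7),(2,2),(4,1)$, which are not in~$\fX$. Now
use~\eqref{eq:pattern}.

Suppose $j\le d/2$. Then the conjugate of $\al=\bigl((t^t)+(t^t)\bigr)\cup(1)$ is a
pattern of~$\la$. By Lemma~\ref{l:glue}, the set $\Phi(\al)$ contains all partitions
obtained by adding a box to an element of $\Phi(t^t)+(t^2)$. The elements of $\fX$ other
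than $(1^2)$ are obtained by adding a box to $\varnothing,(1^3),(1^5),(2),(3)$, which are
not in~$\fX$. For $\rho=(1^2)$, use the pattern $(2,1)$ and $(1^3)\in\Phi(2,1)$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:square}]
Take $h\ge\max\{8,\sqrt{n_0}\}$. By Corollary~\ref{c:large} and
Proposition~\ref{p:small}, for every large admissible~$\la$, the set $\Phi(\la)$
contains all non-exceptional partitions. If $\la$ is not a square, it also contains
the exceptional ones, by Lemma~\ref{l:exc}. If $\la$ is a square, it contains none of
them, by Theorem~\ref{t:IP}. Finally, if $\la\ne\la'$, then $(1^n)\notin\Phi(\la)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mult}]
The upper bound follows from $g(\la,\la,\nu)f^\la\le f^\la f^\nu$. For the lower bound,
fix an integer $B\ge\max\{3,2a^2\}$. Since $n\le2d\la_1$, we have $\la_1\le Bd$. Use the
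moves of \S\ref{ss:moves}, with $h=\lceil2B^2/c\rceil$.

As long as $d$ is large, there is a removable set of cost $O(d)$ whose deletion
preserves $\la_1\le Bd$. To see this, choose a removable $Q$-set $K_1\subset(d/2,d]$ by
the pigeonhole principle. If $\la_1\le2d$, take~$K_1$. Otherwise, there are more than $d$
outer indices. If at least $d/2$ of them have length at least~$2/\de$, they contain a
removable $Q$-set. If not, take $K_1$ together with $B$ disjoint $Q$-sets of indices of
length less than~$2/\de$.

Let $s\ge d^2$ be the current size. If $L(\nu)>cs/B^2$, then $\nu$ has $\Omega(s)$ columns
or $\Omega(s)$ rows of one length $b\le h$, which pay for the move. So we can continue
until we reach $\tilde\la,\tilde\nu\vdash s$, such that either $s$ is bounded, or
$L(\tilde\la)^2L(\tilde\nu)\le cs^2$. The skew shape $\nu/\tilde\nu$ lies in the union of the
first $h$ rows and the first $h$ columns. Hence $f^\nu\le2^n(2h)^nf^{\tilde\nu}$.

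If $s$ is bounded, then $f^\nu=e^{O(n)}$, and the result follows from
Theorem~\ref{t:main}. Otherwise, the hook-length formula gives
$f^{\tilde\la}\ge s!/(2B\sqrt s)^s$, and Proposition~\ref{p:core} gives
$g(\la,\la,\nu)\ge g(\tilde\la,\tilde\la,\tilde\nu)\ge e^{-O(s)}f^{\tilde\nu}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
By a theorem of Berele and Regev~\cite[\S3]{BR}, we have $d(\nu)\le2\,d(\la)^2$ for all
$\nu\in\Phi(\la)$. Let $\la=(m^d,d^{\,m-d})$, where $m=4d^3$ and $d\ge2$. Then
$n=8d^4-d^2\ge7d^4$, so $\la_1\le n^{3/4}$. Since $\sqrt n\ge2d^2+1$, there is $\nu\vdash n$
with $d(\nu)>2d^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:typical}]
The number of self-conjugate partitions of $n$ is $e^{\pi\sqrt{n/6}}\,n^{O(1)}$. Fix
$1/2<\theta<3/4$. If $\la_1>n^\theta$, removing the first row and column leaves a
self-conjugate partition of size at most $n-n^\theta$, which determines~$\la$. The
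proportion of such $\la$ is thus $\exp\bigl(-\Omega(n^{\theta-1/2})\bigr)$. There is at most one
square, so (i) follows.

For~(ii), we have
$f^\la\le\binom n{\la_1}\sqrt{(n-\la_1)!}\le\sqrt{n!}\,(e\sqrt n/\la_1)^{\la_1}$,
cf.~\cite{Slo1}. Hence $\la_1=O(\sqrt n)$ in a Plancherel sequence. A square has dimension
$\sqrt{n!}\,e^{-\Theta(n)}$ by the hook-length formula, so only finitely many terms are
squares.
\end{proof}

\section{Final remarks and open problems}\label{s:fin}

\subsection{}
Several ingredients of the proof have a history. Cutting diagrams into pieces and
applying the semigroup property is the method of~\cite{IP,LS,PP}. The use of modules
generated by a product of two polytabloids in Section~\ref{s:glue} is suggested by the
work on the staircase~\cite{Ike,OAI1}. The extension of sections from a closed orbit
in Lemma~\ref{l:git} is standard in invariant theory.

In Section~\ref{s:core}, the cumulants of characters are those studied by
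\'Sniady~\cite{Sni}, and the elimination step is the Darboux--Crum
transformation~\cite{Crum}. Bounding cumulants by means of a zero-free region is a
familiar technique for partition functions, see e.g.~\cite{Bar}.

\subsection{}
We have not computed the threshold for $n$ in Theorem~\ref{t:main}, and our proof of
Lemma~\ref{l:git} gives no explicit bound. In particular, we recover
Theorem~\ref{t:saxl} only for large~$n$. The small squares, chopped squares and caret
shapes are not covered.

\subsection{}
Lemmas~\ref{l:rows} and~\ref{l:cols} lose logarithmic factors, which we absorb in the
factor~$n^\eta$. We expect that this loss can be avoided.

\begin{conj}
There is $\ve>0$, such that every self-conjugate $\la\vdash n$ with
$\la_1\le\ve\,n^{3/4}$ is either a square or universal.
\end{conj}

\subsection{}
Every large self-conjugate shape in Theorem~\ref{t:mult} has
$g(\la,\la,\nu)=f^\nu e^{-O(n)}$. It would be interesting to find the constant in the
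exponent when $\la$ has a limit shape, and $\nu$ has a few rows of length proportional
to~$n$.

\end{document}
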